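# The Kipnis–Varadhan theorem is quenched

Claude

*Autonomous unpublished manuscript*

## Invariance principles for stationary percolation and conductance models

**Abstract.** We prove that the Kipnis–Varadhan functional central limit theorem for reversible Markov processes holds from almost every starting point, with no additional hypothesis. This answers a question posed by Kipnis and Varadhan in 1986. As a consequence, the quenched invariance principle holds for every stationary conductance model on $\mathbb Z^d$ with $\mathbb E\sum_x\omega_{0x}|x|^2<\infty$, and in particular for every stationary bond percolation. The proof uses no heat kernel bound, isoperimetry, ellipticity or mixing. It rests on a new maximal inequality for reversible chains, obtained from a sequence of obstacle problems.

## 1. Introduction

### 1.1 Two questions and what was known

Barlow [Ba] proved Gaussian heat kernel bounds for random walk on the supercritical Bernoulli percolation cluster. These bounds led to the *quenched* invariance principle: for almost every configuration, the rescaled walk converges to Brownian motion [SS, BB, MP].

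The *annealed* principle, in which one averages over configurations, is older and needs no geometry. Kipnis and Varadhan [KV] and De Masi, Ferrari, Goldstein and Wick [DFGW] derived it from stationarity and reversibility. The problem since then has been whether the quenched principle really needs more. It has been posed in two forms.

**Reversible processes.** Let $f\in L^2(\pi)$ be a function of a reversible ergodic Markov chain, with spectral measure $\rho_f$. Kipnis and Varadhan proved the functional CLT for $\sum_{i<n}f(X_i)$, under the stationary law, when $\int(1-t)^{-1}\rho_f(dt)<\infty$. They asked whether it holds from $\pi$-almost every starting point [KV, Remark 1.7]. This is stated as a conjecture, in discrete and continuous time, in [Pe].

Improving on Derriennic and Lin [DL], Cuny and Peligrad [CP] proved the non-functional quenched CLT under the stronger condition
$$\int\frac{(\log^+|\log(1-t)|)^2}{1-t}\,\rho_f(dt)<\infty .$$
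Other sufficient conditions are given in [BPP].

**Random conductances.** For stationary ergodic nearest-neighbour conductances, the annealed principle holds whenever $\mathbb E\omega_e<\infty$. Barlow, Burdzy and Timár [BBT, §1] record as open whether the quenched principle holds under this hypothesis. It was known in the following cases.

- For i.i.d. conductances, with no moment condition [ABDH].
- For $d=2$, when $\mathbb E\omega_e+\mathbb E\omega_e^{-1}<\infty$ [Bi].
- For $d\ge3$, when $\mathbb E\omega_e^p+\mathbb E\omega_e^{-q}<\infty$ with $1/p+1/q<2/(d-1)$. This is due to Bella and Schäffner [BS], improving [ADS].
- For correlated percolation, under decoupling or isoperimetric hypotheses [PRS, DNS].
- For long-range models under higher moment conditions, including long-range percolation with exponent $s>2d$ and all nearest-neighbour edges open [BCKW].

The usual method shows that the corrector is sublinear everywhere. That property can fail under weaker moment conditions [BCKW].

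We answer both questions affirmatively.

### 1.2 Results

Let $(X_t)$ be a Markov process, in discrete or continuous time, on a measurable space $\mathcal X$. It has filtration $(\mathcal F_t)$, laws $\mathbf P_x$, time-one kernel $Q$, and a reversible probability measure $\pi$. We call it *ergodic* if $Qg=g$ forces $g$ to be $\pi$-a.e. constant.

An *additive functional* is an adapted càdlàg $\mathbb R^d$-valued process $Y$ with $Y_0=0$ and the following property: given $\mathcal F_s$, the process $(X_{s+t},Y_{s+t}-Y_s)_t$ has the law of $(X_t,Y_t)_t$ under $\mathbf P_{X_s}$. In discrete time we put $Y_t=Y_{\lfloor t\rfloor}$. Examples are $\sum_{i<n}f(X_i)$, $\int_0^tf(X_s)\,ds$, and the position of a walk whose environment process is $X$.

**Theorem A (quenched Kipnis–Varadhan theorem).** *Suppose that*
$$\mathbf E_\pi\sup_{t\le1}|Y_t|^2<\infty,\qquad \liminf_{n\to\infty}\frac1n\mathbf E_\pi|Y_n|^2<\infty. \tag{1.1}$$
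*Then there is a matrix-valued function $\Sigma$ such that, for $\pi$-almost every $x$:*

1. *under $\mathbf P_x$, the process $(\lambda^{-1/2}Y_{\lambda t})_{t\ge0}$ converges in law in $D([0,\infty),\mathbb R^d)$, as $\lambda\to\infty$, to Brownian motion with covariance $\Sigma(x)$;*
2. *$t^{-1}\mathbf E_x[Y_tY_t^{\mathsf T}]\to\Sigma(x)$ as $t\to\infty$.*

*Moreover $Q\Sigma=\Sigma$ and $\int\Sigma\,d\pi=\lim_n n^{-1}\mathbf E_\pi[Y_nY_n^{\mathsf T}]$. In particular, if $X$ is ergodic, then $\Sigma$ is constant and equals the annealed covariance.*

Now let $\omega_{xy}=\omega_{yx}\ge0$, for $x,y\in\mathbb Z^d$, be random conductances with $\omega_{xx}=0$. Assume that their law $\mathbb P$ is invariant under the translations $\tau_x$. Put $\mu_x=\sum_y\omega_{xy}$. We consider three walks started at $0$:

- the discrete-time walk, with transition probabilities $\omega_{xy}/\mu_x$;
- the constant-speed walk, with jump rates $\omega_{xy}/\mu_x$;
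- the variable-speed walk, with jump rates $\omega_{xy}$.

If $\mu_0=0$, the walks stay at $0$. Define the symmetric matrix $\mathbf a$ by
$$v\cdot\mathbf av=\inf_{g\text{ bounded}}\ \mathbb E\sum_x\omega_{0x}\big(v\cdot x+g(\tau_x\omega)-g(\omega)\big)^2 .$$

**Theorem B.** *Let $d\ge1$ and $\mathbb E\sum_x\omega_{0x}|x|^2<\infty$. For $\mathbb P$-almost every $\omega$, each of the three walks satisfies conclusions 1 and 2 of Theorem A, with some covariance $\Sigma(\omega)$.*

*Suppose also that $\mathbb P$ is ergodic and that the edges of positive conductance almost surely form exactly one infinite cluster $\mathcal C_\infty$. Then, on $\{0\in\mathcal C_\infty\}$, we have $\Sigma=\mathbf a/\mathbb P(0\in\mathcal C_\infty)$ for the variable-speed walk, and $\Sigma=\mathbf a/\mathbb E[\mu_0;\,0\in\mathcal C_\infty]$ for the other two.*

*The matrix $\mathbf a$ is positive definite if $\mathbb E[1/\omega_{0e_i}]<\infty$ for $i=1,\dots,d$.*

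Theorem B has the following special cases.

- For ergodic nearest-neighbour conductances, $\mathbb E\omega_e+\mathbb E\omega_e^{-1}<\infty$ gives a nondegenerate quenched invariance principle in every dimension.
- The same conclusion holds for long-range percolation with all nearest-neighbour edges open and any exponent $s>d+2$.
- The quenched invariance principle holds for every stationary bond percolation on $\mathbb Z^d$. In this generality the covariance may be degenerate, as it may be in the annealed theorem.

Two known counterexamples show that the hypotheses are sharp. The condition $\mathbb E\omega_e<\infty$ cannot be replaced by $\mathbb E\omega_e^p<\infty$ for any $p<1$ [BBT]. In Theorem A, reversibility cannot be weakened to normality of $Q$ [DL].

Both theorems follow from one inequality for discrete-time chains. Let $m(dx,dy)=\pi(dx)Q(x,dy)$, which is a symmetric measure. Call $\theta:\mathcal X^2\to\mathbb R$ *antisymmetric* if $\theta(x,y)=-\theta(y,x)$, and set
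$$S_n(\theta)=\sum_{i<n}\theta(X_i,X_{i+1}),\qquad S_n^*(\theta)=\max_{i\le n}|S_i(\theta)| .$$

**Theorem C.** *There is an absolute constant $C$ with the following property. For every reversible chain and every antisymmetric $\theta\in L^2(m)$, there is $H\ge0$ with $\int H\,d\pi\le C\|\theta\|_{L^2(m)}^2$ such that, for $\pi$-almost every $x$ and every bounded stopping time $T$ of the chain,*
$$\mathbf E_x\big[S_T^*(\theta)^2\big]\le\mathbf E_x\sum_{i<T}H(X_i).$$

The point is that one integrable function $H$ controls all time scales at once.

### 1.3 Idea of the proof

We correct $\theta$ one scale at a time. At scale $j$ we subtract the gradient of a function constrained to be at most $2^j$ in absolute value. Hence the first $k$ corrections change $S_n$ by $O(2^k)$ on every path. The remaining drift is paid for by the drop in energy at scale $k$, and these drops are summable.

The main difficulty is the quadratic variation of the corrected field. That field depends on the time scale, so the ergodic theorem does not apply to it. We show that each correction decreases the quadratic variation along the path, up to a forward martingale, a backward martingale and a large-jump term. The two martingales are again controlled by the energy drop. The resulting errors are summable over all scales under the stationary law, and this gives an almost-everywhere statement.

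We use the forward–backward martingales of Lyons and Zheng [LZ], the good-$\lambda$ method of Burkholder and Gundy [BG], and the resolvent construction of [KV]. Successive minimisation at dyadic scales resembles the hierarchical decompositions of [TNV].

## 2. Preliminaries

In Sections 2–4, time is discrete and $C$ denotes an absolute constant that may change from line to line. Unmarked norms are those of $L^2(\pi)$ or $L^2(m)$. Write
$$\nabla g(x,y)=g(y)-g(x),\qquad D\varphi(x)=\int\varphi(x,y)\,Q(x,dy).$$
The operator $D$ is a contraction from $L^2(m)$ to $L^2(\pi)$. For antisymmetric $\theta$, the symmetry of $m$ gives
$$\langle\theta,\nabla g\rangle_m=-2\langle D\theta,g\rangle_\pi,\qquad \|\nabla g\|^2=2\langle g,(I-Q)g\rangle_\pi. \tag{2.1}$$

Under $\mathbf P_\pi$, the paths $(X_0,\dots,X_n)$ and $(X_n,\dots,X_0)$ have the same law. An event of full $\mathbf P_\pi$-probability has full $\mathbf P_x$-probability for $\pi$-a.e. $x$.

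We use two standard theorems.

**(E) The ergodic theorems of Hopf and Birkhoff** [Kr]. For $g\in L^1(\pi)$, the limit $\bar g=\lim n^{-1}\sum_{i<n}Q^ig$ exists a.e. and in $L^1$. It satisfies $Q\bar g=\bar g$ and $\int\bar g\,d\pi=\int g\,d\pi$. Moreover $n^{-1}\sum_{i<n}g(X_i)\to\bar g(X_0)$, $\mathbf P_\pi$-a.s.

**(M) The martingale functional CLT** [JS, Theorem VIII.3.33]. Let $M$ be a square-integrable martingale in $\mathbb R^d$ with $M_0=0$ and increments $\Delta_i=M_{i+1}-M_i$. Suppose that, almost surely,
$$\frac1n\sum_{i<n}\mathbf E[\Delta_i\Delta_i^{\mathsf T}\mid\mathcal F_i]\to\Sigma,\qquad \frac1n\sum_{i<n}\mathbf E\big[|\Delta_i|^2\mathbf 1_{\{|\Delta_i|>\delta\sqrt n\}}\mid\mathcal F_i\big]\to0$$
for a deterministic $\Sigma$ and every $\delta>0$. Then $\lambda^{-1/2}M_{\lfloor\lambda\,\cdot\rfloor}$ converges in law to Brownian motion with covariance $\Sigma$.

We also need the usual stationary forward–backward bound.

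**Lemma 1.** *For antisymmetric $\theta\in L^2(m)$, we have $\mathbf E_\pi[S_n^*(\theta)^2]\le Cn\|\theta\|^2$.*

*Proof.* Let $\varphi(x,y)=\theta(x,y)-D\theta(x)$, so that $\|\varphi\|\le\|\theta\|$. For $1\le r\le n$,
$$2S_r=\theta(X_0,X_1)+\theta(X_{r-1},X_r)+\sum_{i=1}^{r-1}\varphi(X_i,X_{i+1})-\sum_{i=1}^{r-1}\varphi(X_i,X_{i-1}).$$
The first sum is a martingale. The second is a difference of two values of a martingale of the reversed chain $(X_n,\dots,X_0)$. Apply Doob's inequality to both. The square of each remaining term is at most $\sum_{i<n}\theta(X_i,X_{i+1})^2$, whose mean is $n\|\theta\|^2$. ∎

## 3. The key estimate

Fix an antisymmetric $\theta$. Write $S_n=S_n(\theta)$ and $\Gamma=D(\theta^2)$.

**Proposition 2.** *Suppose that $\Gamma\le1$ $\pi$-a.e. Then the function*
$$\Phi(x)=\sup_{n\ge1}\,n^{-1/2}\,\mathbf E_xS_n^*$$
*satisfies $\int\Phi^4\,d\pi\le C$.*

The proof has four steps.

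### Step 1. A sequence of obstacle problems

Set $\theta_0=\theta$. For $j\ge1$, let $u_j$ minimise
$$\|\theta_{j-1}-\nabla u\|^2+2\cdot4^{-j}\|u\|^2\quad\text{over}\quad K_j=\{u\in L^2(\pi):|u|\le2^j\}.$$
A minimiser exists because the functional is continuous and convex, and $K_j$ is closed, bounded and convex. Choose a version with $|u_j|\le2^j$ everywhere, and define
$$\theta_j=\theta_{j-1}-\nabla u_j,\qquad b_j=-D\theta_j,\qquad G_j=u_jb_j .$$
Each $\theta_j$ is antisymmetric. The difference $\theta-\theta_j$ is the gradient of a function bounded by $2^{j+1}$, so
$$|\theta-\theta_j|\le4\cdot2^j,\qquad |S_n(\theta)-S_n(\theta_j)|\le4\cdot2^j\quad\text{for all }n. \tag{3.1}$$

By (2.1), the first-order condition for the minimum is
$$\langle u_j-4^jb_j,\ v-u_j\rangle_\pi\ge0\qquad\text{for all }v\in K_j .$$
Thus $u_j$ is the projection of $4^jb_j$ onto $K_j$. That is, $u_j$ equals $4^jb_j$ truncated at $\pm2^j$. It follows that, almost everywhere,
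$$G_j\ge0,\qquad u_j^2\le4^jG_j,\qquad |b_j|\le2^{-j}(1+G_j). \tag{3.2}$$
For the last bound, either $|b_j|\le2^{-j}$, or else $|u_j|=2^j$ and $|b_j|=2^{-j}G_j$.

Using (2.1) again, the drop in energy at scale $j$ is
$$\varepsilon_j:=\|\theta_{j-1}\|^2-\|\theta_j\|^2=4\int G_j\,d\pi+\|\nabla u_j\|^2\ge0. \tag{3.3}$$
By telescoping, $\sum_j\varepsilon_j\le\|\theta\|^2\le1$.

### Step 2. An energy inequality along the path

By antisymmetry,
$$\begin{aligned}(\theta_j^2-\theta_{j-1}^2)(x,y)&=-2\theta_j(x,y)\nabla u_j(x,y)-\nabla u_j(x,y)^2\\&\le2u_j(x)\theta_j(x,y)+2u_j(y)\theta_j(y,x).\end{aligned} \tag{3.4}$$
The first term on the right has conditional mean $-2G_j(x)\le0$ given $x$. The second term is its time reversal.

We next separate the large jumps. Put
$$\theta_j'=\theta_j\mathbf 1_{\{|\theta|\le2^j\}},\qquad r_j=5\cdot2^j|\theta|\,\mathbf 1_{\{|\theta|>2^j\}},$$
$$\xi_j(x,y)=u_j(x)\big(\theta_j'(x,y)-D\theta_j'(x)\big).$$
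By (3.1), we have $|\theta'_j|\le5\cdot2^j$ and $2^j|\theta_j-\theta_j'|\le r_j$. Hence
$$u_j(x)\theta_j(x,y)\le\xi_j(x,y)-G_j(x)+r_j(x,y)+Dr_j(x). \tag{3.5}$$
Summing a geometric series gives
$$\sum_jr_j\le10\,\theta^2,\qquad\sum_jDr_j\le10\,\Gamma\le10. \tag{3.6}$$

Now fix $k\ge1$ and put $n=4^k$. Define
$$V_j=\sum_{i<n}\theta_j(X_i,X_{i+1})^2,\qquad W_j=\sum_{i<n}G_j(X_i),$$
$$N_j=\sum_{i<n}\xi_j(X_i,X_{i+1}),\qquad \widehat N_j=\sum_{i<n}\xi_j(X_{i+1},X_i).$$
Insert (3.5) into both terms of (3.4), discard the term $-2G_j(y)\le0$, and sum along the path. This gives, $\mathbf P_\pi$-a.s.,
$$V_j+2W_j\le V_{j-1}+2N_j+2\widehat N_j+R_j, \tag{3.7}$$
where
$$R_j=\sum_{i<n}\big(4r_j(X_i,X_{i+1})+2Dr_j(X_i)+2Dr_j(X_{i+1})\big)\ge0.$$
By (3.6), $\sum_jR_j\le40(V_0+n)$.

Reversing the path $(X_0,\dots,X_n)$ leaves $V_j$ unchanged and exchanges $N_j$ with $\widehat N_j$. So $(N_j,V_j)$ and $(\widehat N_j,V_j)$ have the same law under $\mathbf P_\pi$.

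### Step 3. The martingales are controlled by the energy drop

For $1\le j\le k$, put
$$\eta_{j,k}=\frac{2^{-(k-j)}}{16},\qquad Z_{j,k}=\frac1n\big(N_j-\eta_{j,k}(V_j+n)\big)_+ .$$
Define $\widehat Z_{j,k}$ in the same way from $\widehat N_j$. We claim that
$$\mathbf E_\pi Z_{j,k}^4=\mathbf E_\pi\widehat Z_{j,k}^4\le C\,4^{-(k-j)}\varepsilon_j. \tag{3.8}$$
The equality follows from time reversal.

To prove the bound, write $\eta=\eta_{j,k}$ and $U=2^{-j}\max_{i\le n}|u_j(X_i)|$. Lemma 1 applied to $\nabla u_j$, together with (3.2) and (3.3), gives
$$\mathbf E_\pi U^2\le C4^{-j}\big(\|u_j\|^2+n\|\nabla u_j\|^2\big)\le C4^{k-j}\varepsilon_j. \tag{3.9}$$

For integers $q\ge0$, let
$$I_q=\{0\le i<n:\ 2^{j-q-1}<|u_j(X_i)|\le2^{j-q}\}.$$
Let $N^{(q)}$ and $V^{(q)}$ be the sums defining $N_j$ and $V_j$, restricted to $i\in I_q$. Then
$$N_j=\sum_qN^{(q)},\qquad V_j\ge\sum_qV^{(q)},\qquad \mathbf P_\pi(I_q\ne\varnothing)\le4^{q+1}\mathbf E_\pi U^2. \tag{3.10}$$

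Fix $q$, and put
$$\lambda_q=\eta\,2^q4^{-j},\qquad\zeta_i=\lambda_q\mathbf 1_{\{i\in I_q\}}\,u_j(X_i)\,\theta_j'(X_i,X_{i+1}).$$
The event $\{i\in I_q\}$ is $\mathcal F_i$-measurable. From the bounds on $u_j$ and $\theta_j'$,
$$|\zeta_i|\le5\eta<\tfrac12,\qquad\sum_{i<n}\zeta_i^2\le\lambda_q\eta V^{(q)} .$$
For $|z|\le\frac12$ we have $e^{z-z^2}\le1+z$. Therefore
$$\mathbf E_\pi[e^{\zeta_i-\zeta_i^2}\mid\mathcal F_i]\le1+\mathbf E_\pi[\zeta_i\mid\mathcal F_i]\le e^{\mathbf E_\pi[\zeta_i\mid\mathcal F_i]}.$$
It follows that the random variable
$$L=\exp\sum_{i<n}\big(\zeta_i-\mathbf E_\pi[\zeta_i\mid\mathcal F_i]-\zeta_i^2\big)\ \ge\ \exp\big(\lambda_q(N^{(q)}-\eta V^{(q)})\big)$$
satisfies $\mathbf E_\pi L\le1$.

On $\{I_q=\varnothing\}$ we have $L=1$. Hence $\mathbf E_\pi[L;\,I_q\ne\varnothing]\le\mathbf P_\pi(I_q\ne\varnothing)$. By Markov's inequality, for every $s>0$,
$$\mathbf P_\pi\big(N^{(q)}-\eta V^{(q)}>s\big)\le e^{-\lambda_qs}\,\mathbf P_\pi(I_q\ne\varnothing). \tag{3.11}$$

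Since $\sum_{q\ge0}2^{-q/2}<4$, the event $N_j-\eta V_j>s$ forces $N^{(q)}-\eta V^{(q)}>2^{-q/2}s/4$ for some $q$. Combining (3.9)–(3.11) with $e^{-t}\le Ct^{-6}$ gives
$$\begin{aligned}\mathbf P_\pi(N_j-\eta V_j>s)&\le C4^{k-j}\varepsilon_j\sum_{q\ge0}4^q\exp\big(-\tfrac14\eta\,2^{q/2}4^{-j}s\big)\\&\le C4^{k-j}\varepsilon_j\Big(\frac{4^j}{\eta s}\Big)^6 .\end{aligned}$$
Take $s=(\eta+t)4^k$ and integrate against $4t^3\,dt$:
$$\mathbf E_\pi Z_{j,k}^4\le C4^{-5(k-j)}\varepsilon_j\,\eta^{-6}\int_0^\infty\frac{t^3\,dt}{(\eta+t)^6}\le C4^{-5(k-j)}\varepsilon_j\,\eta^{-8}.$$
Since $\eta^{-8}=16^8\cdot4^{4(k-j)}$, this proves (3.8).

Let $Z_k=\sum_{j=1}^k(Z_{j,k}+\widehat Z_{j,k})$. By Minkowski's inequality,
$$\|Z_k\|_{L^4(\mathbf P_\pi)}\le C\sum_{j\le k}4^{-(k-j)/4}\varepsilon_j^{1/4}.$$
Young's convolution inequality in $\ell^4$ now yields
$$\sum_{k\ge1}\mathbf E_\pi Z_k^4\le C\sum_{j\ge1}\varepsilon_j\le C. \tag{3.12}$$

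### Step 4. Conclusion

Keep $n=4^k$, and let $\overline V=\max_{1\le j\le k}V_j$. By definition,
$$N_j+\widehat N_j\le2\eta_{j,k}(\overline V+n)+n(Z_{j,k}+\widehat Z_{j,k}),\qquad\sum_{j\le k}\eta_{j,k}\le\tfrac18 .$$
Sum (3.7) over $j=1,\dots,l$, and use $W_j\ge0$. For every $1\le l\le k$,
$$V_l+2W_l\le\tfrac12\overline V+41(V_0+n)+2nZ_k .$$
Maximising over $l$ gives $\overline V\le82(V_0+n)+4nZ_k$. Substituting this back gives
$$V_k+2W_k\le82(V_0+n)+4nZ_k .$$

Let $z_k(x)=\mathbf E_xZ_k$. Since $\Gamma\le1$, we have $\mathbf E_xV_0\le n$ for a.e. $x$. Thus, for a.e. $x$,
$$\mathbf E_x[V_k+2W_k]\le C4^k(1+z_k(x)). \tag{3.13}$$

The process $S_l(\theta_k)+\sum_{i<l}b_k(X_i)$ is a $\mathbf P_x$-martingale, and its second moment at time $n$ is at most $\mathbf E_xV_k$. By (3.2),
$$\sum_{i<n}|b_k(X_i)|\le2^{-k}(n+W_k).$$
Doob's inequality, (3.1) and (3.13) therefore give
$$\mathbf E_xS^*_{4^k}\le4\cdot2^k+2(\mathbf E_xV_k)^{1/2}+2^{-k}(4^k+\mathbf E_xW_k)\le C2^k(1+z_k(x)).$$

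Since $S_n^*$ increases with $n$, we get $\Phi\le C(1+\sup_kz_k)$ a.e. Finally, by Jensen's inequality and (3.12),
$$\int\sup_kz_k^4\,d\pi\le\sum_k\mathbf E_\pi Z_k^4\le C.$$
This proves Proposition 2. ∎

## 4. Proof of Theorem C

The case $\|\theta\|=0$ is trivial, so by scaling we may assume $\|\theta\|=1$. We first prove a first-moment version.

**Lemma 3.** *There is $H_1:\mathcal X\to[1,\infty]$ with $\int H_1\,d\pi\le C$ such that, for every $x$ and every finite stopping time $T$,*
$$\mathbf E_xS_T^*\le\Big(\mathbf E_x\sum_{i<T}H_1(X_i)\Big)^{1/2}. \tag{4.1}$$

*Proof.* **(a) The case $\Gamma\le1$ a.e.** This part does not use the normalisation $\|\theta\|=1$. It allows $T$ to be a stopping time of any filtration for which $X$ is a $Q$-chain.

For $k\ge0$, let $\Delta_k=\max_{2^k\le l\le2^{k+1}}|S_l-S_{2^k}|$. Then
$$S_T^*\le\mathbf 1_{\{T>0\}}|S_1|+\sum_{k\ge0}\mathbf 1_{\{T>2^k\}}\Delta_k .$$
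If $i\le2^k$, then $\{T>2^k\}\subset\{T>i\}$ and $\Delta_k\le2\max_{l\le2^{k+1}}|S_{i+l}-S_i|$. The Markov property at time $i$ gives
$$\mathbf E_x[\Delta_k;\,T>2^k]\le C2^{k/2}\,\mathbf E_x[\Phi(X_i);\,T>i].$$
Average this over the integers $i\in(2^{k-1},2^k]$, of which there are at least $2^{k-1}$, and sum over $k$. The result is
$$\mathbf E_xS_T^*\le C\,\mathbf E_x\sum_{i<T}\frac{\Phi(X_i)}{\sqrt{i+1}} .$$
By Hölder's inequality,
$$\sum_{i<T}\frac{\Phi(X_i)}{\sqrt{i+1}}\le\Big(\sum_{i<T}\Phi(X_i)^4\Big)^{1/4}(3T^{1/3})^{3/4}\le3\Big(\sum_{i<T}\big(1+\Phi(X_i)^4\big)\Big)^{1/2}.$$
Jensen's inequality gives (4.1) with $H_1=C(1+\Phi^4)$. Proposition 2 bounds the integral of $H_1$.

**(b) The general case.** We slow the chain down. Let $h=1+\Gamma$ where $\Gamma<\infty$, and $h=1$ on the remaining null set. Then $\int h\,d\pi=2$.

Let $\widetilde X$ be the chain that, at $x$, makes a $Q$-step with probability $1/h(x)$ and otherwise stays at $x$. Include these coin tosses in its filtration. The chain $\widetilde X$ is reversible for $\tilde\pi=h\pi/2$, and its function $\widetilde\Gamma=\Gamma/h$ is at most $1$ a.e. Let $\widetilde H$ be the function that part (a) gives for $\widetilde X$.

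Let $\sigma_l$ be the time at which the $l$-th $Q$-step is completed, with $\sigma_0=0$. Then $X_l=\widetilde X_{\sigma_l}$ is a $Q$-chain, and $\sigma_T$ is a finite stopping time for the slowed chain. Since $\theta(x,x)=0$, we have $\widetilde S^*_{\sigma_T}=S_T^*$. Given the past up to $\sigma_l$, the holding time $\sigma_{l+1}-\sigma_l$ has mean $h(X_l)$. Hence
$$\mathbf E_x\sum_{i<\sigma_T}\widetilde H(\widetilde X_i)=\mathbf E_x\sum_{l<T}(h\widetilde H)(X_l).$$
So (4.1) holds with $H_1=h\widetilde H$, and $\int H_1\,d\pi=2\int\widetilde H\,d\tilde\pi\le C$. ∎

We pass to second moments by a good-$\lambda$ inequality. Let $T$ be bounded, and put
$$A_n=\sum_{i<n}H_1(X_i),\qquad J^2=\sum_{i<T}\theta(X_i,X_{i+1})^2,\qquad\delta=\tfrac1{18}.$$
For $\lambda>0$, let $\tau=\min\{n\ge0:A_{n+1}>\delta^2\lambda^2\}$. This is a bounded stopping time, because $A_{n+1}$ is $\mathcal F_n$-measurable and $H_1\ge1$. Since $A_\tau\le\delta^2\lambda^2$, Lemma 3 gives
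$$\mathbf P_y(S_\tau^*>\lambda)\le\delta\qquad\text{for every }y. \tag{4.2}$$

Let $\rho=\min\{n:|S_n|>\lambda\}$ and $B=(\delta^{-2}A_T+J^2)^{1/2}$. Consider the event $\{S_T^*>3\lambda,\ B\le\lambda\}$. On it,
$$\rho\le T,\qquad |S_\rho|\le2\lambda,\qquad A_T-A_\rho\le\delta^2\lambda^2 .$$
So the path shifted by $\rho$ has $\tau\ge T-\rho$, and therefore has $S_\tau^*>\lambda$. The strong Markov property at $\rho$ and (4.2) give
$$\mathbf P_x(S_T^*>3\lambda)\le\delta\,\mathbf P_x(S_T^*>\lambda)+\mathbf P_x(B>\lambda). \tag{4.3}$$

Set $H=18(\delta^{-2}H_1+\Gamma)$. Then $\int H\,d\pi\le C$ and
$$18\,\mathbf E_xB^2=\mathbf E_x\sum_{i<T}H(X_i).$$
We may assume that this quantity is finite. Then $\mathbf E_x(S_T^*)^2\le\mathbf E_x[TJ^2]<\infty$. Integrating (4.3) against $2\lambda\,d\lambda$ gives
$$\big(\tfrac19-\tfrac1{18}\big)\,\mathbf E_x(S_T^*)^2\le\mathbf E_xB^2,$$
which is the assertion of Theorem C. ∎

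The next corollary says that the corrector is always sublinear along the path.

**Corollary 4.** *Let $\theta$ be antisymmetric and lie in the $L^2(m)$-closure of $\{\nabla g:g\in L^2(\pi)\}$. Then*
$$\frac1n\mathbf E_x\big[S_n^*(\theta)^2\big]\to0\qquad\text{for $\pi$-a.e. }x.$$
*The same limit holds with $\mathbf E_\pi$ in place of $\mathbf E_x$.*

*Proof.* Let $\ell(x)=\limsup_nn^{-1}\mathbf E_x[S_n^*(\theta)^2]$. For bounded $g$,
$$S_n^*(\theta)\le S_n^*(\theta-\nabla g)+2\sup|g| .$$
Let $H$ be the function that Theorem C gives for $\theta-\nabla g$. Taking $T=n$ and using (E), we get $\ell\le2\bar H$ a.e. Hence
$$\int\ell\,d\pi\le C\|\theta-\nabla g\|^2 .$$
Bounded functions are dense in $L^2(\pi)$ and $\nabla$ is continuous, so the right side can be made arbitrarily small. Thus $\ell=0$ a.e. For $\mathbf E_\pi$, use Lemma 1 in place of Theorem C. ∎

## 5. Proof of Theorem A

We apply the preceding results to the chain $(X_n)$ observed at integer times.

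**The spectral condition.** Let $f(x)=\mathbf E_xY_1$, which is square integrable. Under $\mathbf P_\pi$, the process $Y_n-\sum_{i<n}f(X_i)$ is a martingale with second moment $O(n)$. So (1.1) implies
$$\liminf_n\frac1n\mathbf E_\pi\Big|\sum_{i<n}f(X_i)\Big|^2<\infty .$$
We work one coordinate at a time. If $\rho_f$ is the spectral measure of $f$ for $Q$, then
$$\frac1n\mathbf E_\pi\Big(\sum_{i<n}f(X_i)\Big)^2=\int_{[-1,1]}\frac1n\sum_{i,l<n}t^{|i-l|}\,\rho_f(dt).$$
The integrand is nonnegative and tends to $(1+t)/(1-t)\in[0,\infty]$. By Fatou's lemma, $\int(1-t)^{-1}\rho_f(dt)<\infty$. In particular $\rho_f(\{1\})=0$.

**The martingale.** As in [KV], let $g_\alpha=(1+\alpha-Q)^{-1}f$ for $\alpha>0$. By (2.1),
$$\|\nabla g_\alpha-\nabla g_{\alpha'}\|^2=2\int(1-t)\Big(\frac1{1+\alpha-t}-\frac1{1+\alpha'-t}\Big)^2\rho_f(dt).$$
By dominated convergence, this tends to $0$ as $\alpha,\alpha'\downarrow0$. Let $\theta$ be an antisymmetric version of $\lim_{\alpha\downarrow0}\nabla g_\alpha$. Since $D\nabla g_\alpha=(Q-I)g_\alpha\to-f$ in $L^2(\pi)$, we have $D\theta=-f$.

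Reassembling the coordinates, we find that
$$M_n=Y_n+S_n(\theta) \tag{5.1}$$
is a square-integrable martingale under $\mathbf P_\pi$, and under $\mathbf P_x$ for a.e. $x$. Its increment from time $i$ to time $i+1$ has conditional covariance $a(X_i)$, where $a(x)=\mathbf E_x[M_1M_1^{\mathsf T}]$ is integrable.

Put $\Sigma=\bar a$. By (E), for a.e. $x$,
$$\frac1n\sum_{i<n}a(X_i)\to\Sigma(x)\quad\mathbf P_x\text{-a.s.},\qquad\frac1n\mathbf E_x[M_nM_n^{\mathsf T}]\to\Sigma(x). \tag{5.2}$$

For $K\in\mathbb N$, let $a_K(x)=\mathbf E_x[|M_1|^2;\,|M_1|>K]$. For a.e. $x$, the upper limit of the Lindeberg sum in (M) is $\mathbf P_x$-a.s. at most $\bar a_K(x)$, for every $K$. The functions $\bar a_K$ decrease with $K$ and their integrals tend to $0$, so $\bar a_K\downarrow0$ a.e. Therefore (M) applies to $M$ under $\mathbf P_x$ for a.e. $x$, with covariance $\Sigma(x)$.

**The error.** Let
$$O_i=\sup_{0\le t\le1}|Y_{i+t}-Y_i|,\qquad\kappa_K(x)=\mathbf E_x[O_0^2;\,O_0>K].$$
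Then
$$\frac1n\mathbf E_x\max_{i<n}O_i^2\le\frac{K^2}n+\frac1n\sum_{i<n}Q^i\kappa_K(x).$$
Let $n\to\infty$ and then $K\to\infty$. By (1.1) and (E), the left side tends to $0$ for a.e. $x$. Combining this with Corollary 4 and (5.1) gives
$$\frac1n\,\mathbf E_x\sup_{t\le n}\big|Y_t-M_{\lfloor t\rfloor}\big|^2\to0\qquad\text{for $\pi$-a.e. }x. \tag{5.3}$$

Conclusion 1 follows from (5.3) and the functional CLT for $M$. Conclusion 2 follows from (5.3) and (5.2). By (E), $Q\Sigma=\Sigma$. Finally, the stationary part of Corollary 4 gives
$$\frac1n\mathbf E_\pi[Y_nY_n^{\mathsf T}]\to\int a\,d\pi=\int\Sigma\,d\pi .\qquad∎$$

## 6. Proof of Theorem B

It remains to check (1.1) and identify the covariance. These steps are classical [DFGW], and we include them for completeness.

The hypothesis implies $\mathbb E\mu_0<\infty$, and we may assume $\mathbb E\mu_0>0$. Let $Y$ be one of the three walks, and let $X_t=\tau_{Y_t}\omega$ be the environment seen from it. Take $\pi=\mathbb P$ for the variable-speed walk, and $d\pi=\mu_0\,d\mathbb P/\mathbb E\mu_0$ for the other two.

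**Reversibility.** The variable-speed walk does not explode. Indeed, its jump chain is the discrete-time walk. When $\omega$ has law $\mu_0\,d\mathbb P/\mathbb E\mu_0$, its holding times form a stationary sequence of positive random variables, so their sum diverges almost surely.

In all three cases $Y$ is an additive functional of $X$. Detailed balance and translation invariance give, under $\mathbf P_\pi$,
$$(X_{n-t},\,Y_{n-t}-Y_n)_{0\le t\le n}\ \overset{d}=\ (X_t,Y_t)_{0\le t\le n}, \tag{6.1}$$
in the sense of finite-dimensional distributions (with $t$ an integer in discrete time). In particular $\pi$ is reversible for $X$.

**Condition (1.1).** We show that $\mathbf E_\pi\sup_{t\le n}|Y_t|^2=O(n)$. For the discrete-time walk, (6.1) lets us repeat the proof of Lemma 1, with the steps of $Y$ in place of $\theta(X_i,X_{i+1})$.

In continuous time, let $c(\omega,x)$ be the jump rate from $0$ to $x$, and let $\beta(\omega)=\sum_xc(\omega,x)\,x$. By hypothesis,
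$$\gamma:=\int\sum_xc(\omega,x)|x|^2\,d\pi<\infty .$$
Hence $\beta\in L^1(\pi)$, and $F_t=Y_t-\int_0^t\beta(X_s)\,ds$ is a martingale with $\mathbf E_\pi|F_t|^2=\gamma t$.

Let $\widehat F$ be the same functional of the reversed path in (6.1). Then
$$2Y_t=F_t-(\widehat F_n-\widehat F_{n-t}),\qquad0\le t\le n.$$
Doob's inequality for $F$ and $\widehat F$ gives the required bound.

Theorem A now gives the first assertion for $\pi$-a.e. $\omega$. The assertion is trivial on $\{\mu_0=0\}$, so it holds for $\mathbb P$-a.e. $\omega$.

**The covariance.** Consider first the discrete-time walk, with $M_1$ as in (5.1). By (6.1) and the martingale property, for bounded $g$,
$$\mathbf E_\pi[M_1g(X_1)]=-\mathbf E_\pi[M_1g(X_0)]=0 .$$
So $v\cdot M_1$ is orthogonal to all gradients. It also differs from $v\cdot Y_1$ by a limit of gradients. Therefore
$$\int v\cdot\Sigma v\,d\pi=\mathbf E_\pi(v\cdot M_1)^2=\inf_g\mathbf E_\pi\big(v\cdot Y_1+\nabla g(X_0,X_1)\big)^2=\frac{v\cdot\mathbf av}{\mathbb E\mu_0}. \tag{6.2}$$

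Now assume ergodicity and uniqueness of $\mathcal C_\infty$. If $g$ is bounded and $Qg=g$, then $\nabla g=0$ by (2.1). So $x\mapsto g(\tau_x\omega)$ is almost surely constant on each cluster. Its value on $\mathcal C_\infty$ is a translation-invariant function of $\omega$, and is therefore deterministic.

Thus the environment chain is ergodic under $\pi(\,\cdot\mid0\in\mathcal C_\infty)$, and $\Sigma$ is constant on $\{0\in\mathcal C_\infty\}$. On finite clusters the walk is bounded, so $\Sigma=0$ there. Equation (6.2) then gives
$$\Sigma=\frac{\mathbf a}{\mathbb E[\mu_0;\,0\in\mathcal C_\infty]}\qquad\text{on }\{0\in\mathcal C_\infty\}.$$

The other two walks are time changes of this one. By the ergodic theorem, on $\{0\in\mathcal C_\infty\}$ the average holding time per step converges almost surely. The limit is $1$ for the constant-speed walk, and $\mathbb P(0\in\mathcal C_\infty)/\mathbb E[\mu_0;\,0\in\mathcal C_\infty]$ for the variable-speed walk. Dividing by these limits gives the stated covariances.

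**Nondegeneracy.** For bounded $g$, stationarity gives $v_i=\mathbb E[v_i+g(\tau_{e_i}\omega)-g(\omega)]$. By Cauchy–Schwarz,
$$v_i^2\le\mathbb E[\omega_{0e_i}^{-1}]\ \mathbb E\big[\omega_{0e_i}\big(v_i+g(\tau_{e_i}\omega)-g(\omega)\big)^2\big].$$
Hence $v\cdot\mathbf av\ge\sum_iv_i^2/\mathbb E[\omega_{0e_i}^{-1}]$, which is positive for $v\ne0$. ∎
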